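\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb,mathtools,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ul}{\underline{\lambda}}
\newcommand{\um}{\underline{\mu}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ang}[1]{\langle#1\rangle}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\reg}{reg}

\begin{document}

\title[A complete intersection theorem for general linear groups]{A complete intersection theorem for\\finite general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A set of matrices in $\GL(n,q)$ is $t$-intersecting if any two of them agree on some $t$-dimensional subspace of $\FF_q^n$. We determine the largest $t$-intersecting sets for all $n$, $t$, and $q$. They are the cosets of pointwise stabilisers of $t$-dimensional subspaces and the transposes of these cosets, except when $q=2$ and $t=n-2\ge2$. In that case they are the translates of the set formed by the identity and all transvections. The answer was previously known when $n\ge Ct$ for a large constant $C$. The proof combines linear programming bounds for the rank distance with a local counting argument and the character theory of $\GL(n,q)$.
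\end{abstract}

\maketitle

\section{Introduction and results}

The Erd\H{o}s--Ko--Rado Theorem~\cite{EKR} describes the largest $t$-intersecting families of $k$-subsets of an $n$-set when $n$ is large compared to $k$ and $t$. The Complete Intersection Theorem of Ahlswede and Khachatrian~\cite{AK} removes the hypothesis on $n$. For the symmetric group, the case of fixed $t$ and large $n$ was treated by Ellis, Friedgut, and Pilpel~\cite{EFP}, and the case of arbitrary $t$ and large $n$ by Keller, Kupavskii, Lifshitz, and Sheinfeld~\cite{KKLS}.

Here we solve the corresponding problem for $G_n=\GL(n,q)$, with no restriction on the parameters. A subset $Y$ of $G_n$ is \emph{$t$-intersecting} if $\rk(x-y)\le n-t$ whenever $x,y\in Y$. A \emph{$t$-coset} consists of all elements of $G_n$ that agree with a given one on a given $t$-dimensional subspace. The $t$-cosets and their transposes are $t$-intersecting sets of size $\prod_{i=t}^{n-1}(q^n-q^i)$.

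For $t=1$ this size is known to be optimal (see~\cite{GW}, for example). The extremal sets for $t=1$ were found by Ahanjideh~\cite{Aha} when $n=2$. When $q=2$ they are given by a theorem of Meagher and Spiga~\cite{MS1,MS2} and Spiga~\cite{Spi}: a largest intersecting set in $\PGL(n,q)$, acting on projective points, is a coset of the stabiliser of a point or of a hyperplane.

Ernst and Schmidt~\cite{ES} proved that $t$-cosets are optimal for fixed $q$ and $t$ and large~$n$, and conjectured that only $t$-cosets and their transposes are extremal in this range. Ellis, Kindler, and Lifshitz~\cite{EKL} proved the bound and the conjecture for $n\ge n_0(t)$. The best result to date is due to Kelman, Lindzey, and Sheinfeld~\cite{KLS}, who use global hypercontractivity to reach $n\ge Ct$ for an absolute constant $C$. Our main result covers the whole range.

\begin{theorem}\label{thm:main}
Let $q$ be a prime power and let $1\le t\le n$, excluding the case that $q=2$ and $t=n-2\ge2$. Then every $t$-intersecting set $Y$ in $G_n$ satisfies
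\[
\abs{Y}\le\prod_{i=t}^{n-1}(q^n-q^i),
\]
with equality if and only if $Y$ or $Y^T$ is a $t$-coset.
\end{theorem}

In the excluded case the $t$-cosets, which have size $3\cdot2^{2n-3}$, are not optimal.

\begin{theorem}\label{thm:ball}
Let $n\ge4$. Then every $(n-2)$-intersecting set $Y$ in $\GL(n,2)$ satisfies
\[
\abs{Y}\le 1+(2^n-1)(2^{n-1}-1),
\]
with equality if and only if $Y=\{y\in\GL(n,2):\rk(y-x)\le1\}$ for some $x\in\GL(n,2)$.
\end{theorem}

The results of~\cite{EKL,KLS} hold under the weaker assumption that $\dim\ker(x-y)$ never equals $t-1$, and~\cite{ES} also treats cross-intersecting and $t$-space-intersecting sets. We do not consider these variants.

For the space of all $n\times n$ matrices, the analog of Theorem~\ref{thm:main} holds without exception. This was shown by Tanaka~\cite{Tan}, following work of Delsarte~\cite{Del} and Huang~\cite{Hua}. As in~\cite{EKL,KLS}, we regard $G_n$ as a dense subset of that space, but we do not use hypercontractivity. Instead we count the pairs in $Y$ whose difference has rank one. Delsarte's linear programming method shows that a large $t$-intersecting set has many such pairs. An elementary argument shows that, unless $Y$ or $Y^T$ lies in a $t$-coset, most elements of $Y$ belong to few of them.

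Section~\ref{sec:GL} collects background. The two estimates are proved in Sections~\ref{sec:LP} and~\ref{sec:local}. Theorems~\ref{thm:main} and~\ref{thm:ball} are proved in Sections~\ref{sec:main} and~\ref{sec:ball}, apart from two families of parameters with $q=2$, which are postponed to Section~\ref{sec:small}.

\section{The finite general linear groups}\label{sec:GL}

We write $\qbin{m}{k}$ for the $q$-binomial coefficient and put
\[
[m]=\frac{q^m-1}{q-1},\qquad \psi_m=\prod_{i=1}^m(q^i-1),\qquad \kappa_m=\prod_{i=1}^m(1-q^{-i}).
\]
For all $m$, the number $\kappa_m$ exceeds $0.2887$ if $q=2$, exceeds $0.56$ if $q=3$, and exceeds $0.688$ if $q\ge4$. Throughout the paper,
\[
d=n-t,\qquad h=\kappa_dq^{nd},\qquad \pi=\frac{\kappa_{n-1}}{\kappa_t},\qquad \zeta=\frac{q^{2-2t}}{(q^2-1)(q^2-q)}.
\]
Thus $h$ is the size of a $t$-coset. Unless stated otherwise, we assume that $2\le d\le n-1$.

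\subsection{The rank distance}

Let $M_n$ be the space of $n\times n$ matrices over $\FF_q$ with distance $\rk(x-y)$. Let $V$ and $V^*$ be the spaces of column and row vectors. Two matrices are \emph{neighbours} if their distance is $1$ and \emph{opposite} if it is $d$. An \emph{anticode} is a subset of $M_n$ of diameter at most $d$, so the $t$-intersecting sets are the anticodes contained in $G_n$.

A \emph{flat} through $x$ consists of all $y\in M_n$ such that the column space of $y-x$ lies in a given $d$-space, or of all $y$ such that the row space of $y-x$ lies in a given $d$-space. The nonempty intersections of flats with $G_n$ are the $t$-cosets and their transposes. A \emph{line} is a set $x+uV^*$ or $x+Vv$, where $u\in V$ and $v\in V^*$ are nonzero. For $x\in G_n$, the matrix $x+uv$ is invertible if and only if $1+vx^{-1}u\ne0$. Hence each line through $x$ contains exactly
\[
L=q^n-q^{n-1}-1
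\]
invertible neighbours of $x$.

\begin{lemma}\label{lem:rank}
Let $D\in M_n$ have rank $r$, column space $I$, and row space $R$. Define a nondegenerate pairing of $R$ and $I$ by $\ang{v,Dw}=vw$.
\begin{enumerate}[(i)]
\item We have $\rk(D+uv)\le r$ if and only if $u\in I$ or $v\in R$. We have $\rk(D+uv)<r$ if and only if $u\in I$, $v\in R$, and $\ang{v,u}=-1$.
\item If $u\in I$, $v\notin R$, $u'\notin I$, $v'\in R$, and $\rk(D+uv+u'v')\le r$, then $\ang{v',u}=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose bases in which $D$ is the identity matrix of order $r$ bordered by zeros. Then (i) is immediate. In (ii) we can arrange that $D+uv+u'v'$ is the matrix $\left[\begin{smallmatrix}1&u\\v'&0\end{smallmatrix}\right]$ of order $r+1$ bordered by zeros. This block has determinant $-\ang{v',u}$.
\end{proof}

\begin{lemma}\label{lem:near}
Let $C$ be a flat and let $w\notin C$. At most $\qbin d2q^{2+n(d-2)}$ elements of $C$ are at distance less than $d$ from $w$, and at most $\zeta h$ of them are invertible.
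\end{lemma}
\begin{proof}
After transposing if necessary, $C$ consists of the matrices that agree with some $x$ on a $t$-space $T$. Choose a nonzero $b\in(x-w)T$ and a complement $T'$ of $T$. If $y\in C$ and $\rk(y-w)<d$, then $y-w$ maps some $2$-space of $T'$ into $\ang b$. There are $\qbin d2$ such $2$-spaces, and on each of them at most $q^2$ restrictions of $y$ are possible. This gives the first bound. The restrictions of the invertible elements of $C$ are equidistributed over $(q^n-q^t)(q^n-q^{t+1})$ values. Dividing $q^2\qbin d2$ by this number gives $\zeta$.
\end{proof}

\subsection{Characters}

We use the following facts from~\cite{Gre} and~\cite[Ch.~IV]{Mac}, with the conventions of~\cite[\S~2]{ES}. Let $\Lambda_n$ be the set of maps $\ul$ from the monic irreducible polynomials $f\ne X$ over $\FF_q$ to partitions such that $\sum_f\abs{\ul(f)}\deg f=n$. It indexes the irreducible characters $\chi^{\ul}$ of $G_n$. We identify a partition $\alpha$ with the map $X-1\mapsto\alpha$, so that $\chi^{(n)}$ is trivial. Under parabolic induction $\odot$, the class functions of all the groups $G_n$ form a tensor product of rings of symmetric functions, one for each $f$. The character $\chi^{\ul}$ corresponds to the product of the Schur functions $s_{\ul(f)}$.

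The assignment $\rho(\ul)=\chi^{\ul}(1)/\psi_n$ extends to a homomorphism on this ring. Its values are given by the hook-length formula. In particular,
\[
\rho(f\mapsto(k))=\prod_{i=1}^k\frac1{q^{i\deg f}-1}\qquad\text{and}\qquad\rho((1^k))=\frac{q^{\binom k2}}{\psi_k}.
\]
Let $\rho(\ul/\um)$ be the value of $\rho$ on the product of the skew Schur functions $s_{\ul(f)/\um(f)}$, and put
\[
r_{\um}(\ul)=\rho(\ul/\um)/\rho(\ul).
\]
This number is nonnegative and is a product of one factor for each $f$.

Let $H_m\le G_n$ be the pointwise stabiliser of a subspace $U$ of codimension $m$. A class function $\phi$ of $G_m$ lifts to $H_m$ through the action on $V/U$. The lift induces to $\reg_{n-m}\odot\phi$, where $\reg_{n-m}$ is the regular character of $G_{n-m}$. For $\um\in\Lambda_m$ and a class function $F$ of $G_n$, put
\[
T_{\um}(F)=\frac{\psi_n}{\psi_{n-m}}\,\ang{F,\reg_{n-m}\odot\chi^{\um}}.
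\]
Expanding the regular character gives
\begin{equation}\label{eqn:moment}
T_{\um}\big(\chi^{\ul}/\chi^{\ul}(1)\big)=r_{\um}(\ul).
\end{equation}

\begin{lemma}\label{lem:moments}
If $T_{\um}(F)=0$ for all $\um\in\Lambda_0\cup\dots\cup\Lambda_d$, then $F(x)=0$ whenever $\rk(x-1)\le d$.
\end{lemma}
\begin{proof}
The function $\reg_{n-m}\odot\phi$ vanishes at $x$ if $\rk(x-1)>m$. If $\rk(x-1)=m$, its value is a fixed nonzero multiple of $\phi(\bar x)$, where $\bar x$ is induced by $x$ on $V/\ker(x-1)$. The Jordan form of $\bar x$ determines that of $x$. By triangularity, these functions with $m\le d$ span all class functions supported on $\{x:\rk(x-1)\le d\}$.
\end{proof}

\section{Linear programming bounds}\label{sec:LP}

We work in Delsarte's association scheme of bilinear forms~\cite{Del}. Let $\omega$ be a nontrivial additive character of $\FF_q$. For a real function $g$ on $M_n$, write $\hat g(z)=\sum_xg(x)\,\omega(\operatorname{tr}zx)$ and
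\[
A_r=\sum_{\rk(x-y)=r}g(x)g(y),\qquad W_j=q^{-n^2}\sum_{\rk z=n-j}\abs{\hat g(z)}^2.
\]
Each $W_j$ is nonnegative and is a fixed linear combination of $A_0,\dots,A_n$. Poisson summation gives
\begin{equation}\label{eqn:poisson}
\sum_j\qbin jkW_j=q^{-nk}\sum_{\dim U=n-k}\;\sum_{x|_U=y|_U}g(x)g(y).
\end{equation}
We shall compare the quantities
\[
Q=A_0+\frac{A_1}{[n]}\qquad\text{and}\qquad S=q^{-nd}\Big(\sum_xg(x)\Big)^2.
\]
The cases $k=0$ and $k=1$ of~\eqref{eqn:poisson} read
\begin{equation}\label{eqn:AQ}
A_0=\sum_jW_j,\qquad(1-q^{-n})Q=\sum_j(q^j-1)W_j.
\end{equation}

Suppose that $g$ is supported on an anticode. Then there are unique numbers $c_0,\dots,c_d$ such that $A_r=\sum_ec_eN(e,r)$ for all $r$, where $N(e,r)=\qbin er\prod_{i<r}(q^n-q^i)$ counts the $e\times n$ matrices of rank $r$. Consequently
\begin{equation}\label{eqn:c}
A_0=\sum_ec_e,\quad Q=\sum_ec_eq^e,\quad S=\sum_ec_eq^{n(e-d)},\quad A_d=c_d\prod_{i<d}(q^n-q^i).
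\end{equation}
The sequence $N(e,\cdot)$ arises from the normalised characteristic function of the space of matrices supported on the first $e$ rows. For this function $W_j=N(n-e,n-j)/q^{n(n-e)}$. By linearity, the numbers $w_j=(\kappa_j/\kappa_n)W_j$ therefore satisfy
\[
w_j=\sum_{e\le j}c_e\qbin{n-e}{j-e}q^{-n(j-e)}\qquad(0\le j\le d).
\]
By $q$-binomial inversion we obtain, for every function $\phi$ on $\{0,\dots,d\}$,
\begin{equation}\label{eqn:inv}
\sum_{e=0}^dc_e\phi(e)=\sum_{j=0}^dw_j\sum_{e=j}^d(-1)^{e-j}k_{j,e}\,\phi(e),\qquad k_{j,e}=q^{\binom{e-j}2-n(e-j)}\qbin{n-j}{e-j}.
\end{equation}
Note that
\begin{equation}\label{eqn:ratio}
\frac{k_{j,e+1}}{k_{j,e}}=\frac{q^{e-j-n}(q^{n-e}-1)}{q^{e-j+1}-1}<\frac{q^{-e}}{q-1}.
\end{equation}
Hence all inner sums in~\eqref{eqn:inv} are nonnegative if $\phi$ is nonnegative and nonincreasing.

\begin{lemma}\label{lem:few}
If each element of an anticode $B$ is opposite to at most $s$ elements of $B$, then $\abs B\le q^{n(d-1)}+s/\pi$.
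\end{lemma}
\begin{proof}
Take $g=1_B$. Put $\phi(e)=1-q^{n(e-d+1)}$ for $e<d$ and $\phi(d)=0$. Then~\eqref{eqn:c} and~\eqref{eqn:inv} give $q^nS\le A_0+(q^n-1)c_d$. Equivalently $\abs B^2\le q^{n(d-1)}\abs B+A_d/\pi$, and we have $A_d\le s\abs B$.
\end{proof}

\begin{lemma}\label{lem:LP}
Put $\theta=1$ if $q\ge3$. If $q=2$, assume that $d\ge3$, and put $\theta=0$ for odd $d$ and $\theta=1/5$ for even $d$. If $g$ is supported on an anticode, then
\[
Q+\theta A_0\ge(q^d+\theta)S.
\]
\end{lemma}
\begin{proof}
Apply~\eqref{eqn:inv} to $\phi(e)=q^e+\theta-(q^d+\theta)q^{n(e-d)}$. We show that all inner sums are nonnegative. The quotient $\phi(e)/(q^e+\theta)$ decreases to $0$. By~\eqref{eqn:ratio}, the ratio of the moduli of consecutive terms is thus at most
\[
\frac{q^{-e}}{q-1}\cdot\frac{q^{e+1}+\theta}{q^e+\theta}.
\]
This is at most $1$ unless $q=2$ and $e=0$.

It remains to consider $q=2$ and $j=0$. Put $P_m=\psi_m^{-1}\prod_{i=1}^m(1-2^{i-n})$. Since $k_{0,e}=\psi_e^{-1}\prod_{i=0}^{e-1}(1-2^{i-n})$, induction on $m$ gives
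\[
\sum_{e=0}^m(-2)^ek_{0,e}=(-1)^mP_m,\qquad\sum_{e=0}^m(-2^n)^ek_{0,e}=(-2^n)^mP_m.
\]
So the inner sum equals
\[
(-1)^{d-1}(1-2^{-t})P_{d-1}+\theta\sum_{e=0}^{d-1}(-1)^ek_{0,e}(1-2^{n(e-d)}).
\]
This is positive for odd $d$. For even $d\ge4$ we have $P_{d-1}<1/21$. The last sum is then at least $\frac67k_{0,2}(1-2^{-2n})>1/4$, as we see by pairing consecutive terms. Since $1/20>1/21$, we are done.
\end{proof}

\begin{lemma}\label{lem:eps}
Let $q=2$. There are numbers $\varepsilon_j$ such that $S=\sum_j\varepsilon_jW_j$ for all $g$ supported on an anticode, where $\varepsilon_j=1$ for $j\ge d$ and
\[
\varepsilon_{d-1}=1-\frac{\kappa_{d-1}}{\kappa_{n-1}},\qquad\varepsilon_j\le\frac{9.3}{4^d}\quad(1\le j\le d-2),\qquad\varepsilon_0\le\frac{3.47}{\psi_d}.
\]
If $(n,d)=(5,3)$, then $\varepsilon_0\le0$, $\varepsilon_1=3/35$, and $\varepsilon_2=-23/105$.
\end{lemma}
\begin{proof}
Apply~\eqref{eqn:inv} to $A_0-S$ and use~\eqref{eqn:AQ}. This gives the identity with
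\[
\varepsilon_j=1-\frac{\kappa_j}{\kappa_n}\sum_{e=j}^d(-1)^{e-j}k_{j,e}(1-2^{n(e-d)})\qquad(j<d),
\]
from which the exact values follow. Put $s=d-j$. The $q$-binomial theorem and its version for partial sums give
\[
\sum_{e=j}^n(-1)^{e-j}k_{j,e}=\frac{\kappa_n}{\kappa_j},\qquad\sum_{e=j}^d(-1)^{e-j}k_{j,e}2^{n(e-d)}=(-1)^s\,\frac{1-2^{-t}}{1-2^{j-n}}\,k_{j,d}.
\]
Therefore
\[
(-1)^s\,\frac{\kappa_n}{\kappa_j}\,\varepsilon_j=\frac{1-2^{-t}}{1-2^{j-n}}\,k_{j,d}-k_{j,d+1}+k_{j,d+2}-\cdots,
\]
which lies between $0$ and $k_{j,d}$ by~\eqref{eqn:ratio}. We have $k_{0,d}\le1/\psi_d$ and $1/\kappa_n<3.47$. For $1\le j\le d-2$, we have $k_{j,d}\le2^{\binom s2-sd}/\kappa_s\le\frac{16}3\,4^{-d}$ and $\kappa_j/\kappa_n<1.74$.
\end{proof}

The next lemma records what is gained when all matrices involved are invertible.

\begin{lemma}\label{lem:G}
Let $g$ be supported on $G_n$.
\begin{enumerate}[(i)]
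\item If $t<d$, then $W_{d-1}\ge W_d/q$.
\item If $t<d$ and $q=2$, then $W_{d-1}+\frac13W_{d+1}\ge W_d$.
\item If $n\in\{8,9\}$ and $q=2$, then $W_3\ge\frac25W_4$.
\end{enumerate}
\end{lemma}
\begin{proof}
The right hand side of~\eqref{eqn:poisson} is the quadratic form of a central element of the group algebra, namely $q^{-nk}$ times the sum of the $\qbin nk$ conjugates of the subgroup $H_k$. By Frobenius reciprocity and~\eqref{eqn:moment}, this element acts on the $\ul$-isotypic component by the scalar $q^{-\binom{k+1}2}r_{(k)}(\alpha)$, where $\alpha=\ul(X-1)$. Define $\nu_\alpha$ by the triangular system
\begin{equation}\label{eqn:nu}
\sum_{j=k}^n\qbin jk\nu_\alpha(j)=q^{-\binom{k+1}2}\rho(\alpha/(k))\qquad(0\le k\le n).
\end{equation}
Then $(W_j)$ is a nonnegative combination of the sequences $\nu_\alpha$ with $\abs\alpha\le n$, so it suffices to prove the inequalities for these. Put $m=\alpha_1$. We have $\nu_\alpha(j)=0$ for $j>m$ and $\nu_\alpha(m)>0$. We may therefore assume that $m\ge d$, where $d=4$ in (iii).

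For $\alpha_2\le k\le m$, the first row of $\alpha/(k)$ is disconnected from the rest, and so $\rho(\alpha/(k))=\rho((\alpha_2,\alpha_3,\dots))/\psi_{m-k}$. Comparing coefficients of $z^{m-k}$ in
\[
\prod_{i=0}^k\frac1{1-q^iz}\;\prod_{i\ge1}\frac1{1-q^{-i}z}=\prod_{i\ge0}\frac1{1-q^{k-i}z}
\]
gives $\sum_{j=k}^m\qbin jkq^{j-m}/\kappa_{m-j}=q^{k(m-k)}/\kappa_{m-k}$. It follows that $\nu_\alpha(j)$ is a fixed positive multiple of $q^{j-m}/\kappa_{m-j}$ for $\alpha_2\le j\le m$. If $\alpha_2<d$ and $s=m-d$, then
\[
\frac{\nu_\alpha(d-1)}{\nu_\alpha(d)}=\frac1{q-q^{-s}},\qquad\frac{\nu_\alpha(d+1)}{\nu_\alpha(d)}=q(1-q^{-s}).
\]
This implies all three inequalities; for (ii) consider $s=0$, $s=1$, and $s\ge2$ in turn.

Since $\alpha_2\le n-m\le t$, only the partitions $(4,4)$, $(4,4,1)$, and $(5,4)$ in (iii) remain. The characters indexed by $(4,1)$, $(5,1)$, $(4,2)$, and $(4,1,1)$ have degrees $30$, $62$, $588$, and $1240$. From Pieri's rule and~\eqref{eqn:nu} we find that $\nu_\alpha(4)>0$ and that $\nu_\alpha(3)/\nu_\alpha(4)$ equals
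\[
\frac{16\cdot30}{31}-15,\qquad\frac{16\cdot1828}{63\cdot30}-15,\qquad\frac{512\cdot650}{63\cdot31}-170,
\]
respectively. Each of these exceeds $2/5$.
\end{proof}

\section{Counting neighbours}\label{sec:local}

In this section $Y$ is an anticode in $G_n$. The \emph{degree} of $x\in Y$ is the number of its neighbours in $Y$. Put $\Delta=q^n-q^{n-1}-q^d$, which is nonnegative, and
\[
K=[d](q^d-1)+([d-1]+1)\Delta.
\]
Note that $L=\Delta+q^d-1$. The orthogonality used in the next proof is in the spirit of Flanders's argument for linear spaces of matrices of bounded rank~\cite{Fla}.

\begin{lemma}\label{lem:pair}
Let $x,y\in Y$ be opposite, both of degree greater than $K$. Then some flat through $x$ and $y$ contains every element of $Y$ that is a neighbour of, or opposite to, one of $x$ and $y$.
\end{lemma}
\begin{proof}
Let $I$ and $R$ be the column and row spaces of $y-x$. By Lemma~\ref{lem:rank}(i), each neighbour $x+uv\in Y$ has $u\in I$ or $v\in R$. Let $U_x\le I$ be spanned by the $u$ that occur with $v\notin R$, and let $U_x'\le R$ be spanned by the $v$ that occur with $u\notin I$. Define $U_y$ and $U_y'$ in the same way. By Lemma~\ref{lem:rank}(ii),
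\[
\dim U_x+\dim U_y'\le d,\qquad\dim U_y+\dim U_x'\le d.
\]
Put $a=\dim U_x$ and $b=\dim U_x'$. Exchanging $x$ with $y$ and transposing if necessary, we may assume that $a+b\le d$ and $b\le a$.

We count the neighbours $x+uv\in Y$. Each $1$-space $\ang u\le U_x$ contributes at most $L$. Each other $\ang u\le I$ contributes at most $q^d-1$, and at most $q^d-1-q^{d-1}$ if $Rx^{-1}u\ne0$. The remaining neighbours have $u\notin I$ and $\ang v\le U_x'$. Each such $\ang v$ contributes at most $\Delta$ if $vx^{-1}I=0$, and at most $\Delta+q^{d-1}$ otherwise.

Suppose that $a<d$. If $vx^{-1}I\ne0$ for some $v\in R$, then at least $q^{d-1}-q^{d-2}$ of the $1$-spaces of $I$ outside $U_x$ satisfy $Rx^{-1}u\ne0$. Since $b\le d/2$, this number is at least $[b]$. So the savings of $q^{d-1}$ make up for the excesses, and the degree of $x$ is at most
\[
[d](q^d-1)+([a]+[b])\Delta\le K.
\]
This is a contradiction. Hence $a=d$ and $U_x'=U_y'=0$. Thus all neighbours of $x$ and $y$ in $Y$ lie in the flat $C$ through $x$ defined by $I$.

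Suppose that $y'\in Y\setminus C$ is opposite to $x$. The column space $I'$ of $y'-x$ differs from $I$. By Lemma~\ref{lem:rank}(i), each $\ang u\le I$ outside $I'$ contributes at most $q^d-1$ neighbours of $x$. So the degree of $x$ is at most $[d](q^d-1)+[d-1]\Delta\le K$, again a contradiction. The same argument applies to $y$.
\end{proof}

\begin{proposition}\label{pro:sparse}
Suppose that $\abs Y\ge h$ and that $Y$ lies in no flat. Then at least $\sigma q^{nd}$ elements of $Y$ have degree at most $K$, where
\[
\sigma=\kappa_d(1-\zeta/\pi)-q^{-n}.
\]
\end{proposition}
\begin{proof}
Let $B$ be the set of elements of degree greater than $K$, and let $x\in B$. Two distinct flats through $x$ share at most $\max\{[d-1]L,[d](q^d-1)\}\le K$ invertible neighbours of $x$. Hence Lemma~\ref{lem:pair} gives the same flat $C$ for all $y\in B$ opposite to $x$. If there are such $y$, fix $w\in Y\setminus C$. Then each of them lies in $C$ and is at distance less than $d$ from $w$. By Lemma~\ref{lem:near}, there are at most $\zeta h$ of them. Lemma~\ref{lem:few} now gives $\abs B\le q^{n(d-1)}+\zeta h/\pi$.
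\end{proof}

For $q=2$ and $t\ge2$, we have $\zeta\le1/24$ and $\pi>0.769$, so that
\begin{equation}\label{eqn:sigma}
\sigma\ge0.9458\,\kappa_d-2^{-d-2}>0.
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

The case $d=0$ is trivial. If $d=1$, then the elements of $Y$ are pairwise neighbours, so $Y$ lies in a line, which is then a flat. Since $\GL(n,2)=\PGL(n,2)$, the case $(q,t)=(2,1)$ is the theorem of~\cite{MS1,MS2,Spi} quoted in the introduction.

In the remaining cases, we call an anticode $Y\subseteq G_n$ a \emph{counterexample} if $\abs Y\ge h$ and $Y$ lies in no flat. We must show that there is none. Suppose that $Y$ is a counterexample. Let $Y'$ be its set of elements of degree at most $K$, and take $g=\abs{Y'}^{-1/2}1_{Y'}$. By Proposition~\ref{pro:sparse},
\begin{equation}\label{eqn:setup}
A_0=1,\qquad S\ge\sigma,\qquad Q\le1+K/[n].
\end{equation}

\subsection{The case $q\ge3$}

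Lemma~\ref{lem:LP} gives
\begin{equation}\label{eqn:q3}
(q^d+1)\sigma\le2+K/[n].
\end{equation}
Since $K=(q^{d-1}-1)(q^d-1)+([d-1]+1)L$, we have
\[
K/[n]\le(q-1)(q^{d-1}-1)q^{-t}+(1-q^{-1})(q^{d-1}+q-2).
\]

If $q\ge4$, then $\zeta\le1/180$ and $\pi>0.9$, so $\sigma>2/3$. The right hand side of~\eqref{eqn:q3} is at most $2(q-1)q^{d-2}+q-1<\frac58q^d$, a contradiction.

If $q=3$ and $n\ge4$, then $\zeta\le1/48$ and $\pi>0.84$, so $\sigma>0.53$. For $d\ge3$ we use $K/[n]\le\frac49\,3^d$. For $d=2$ we have $t\ge2$ and $K/[n]\le28/9$. In both cases~\eqref{eqn:q3} fails.

If $q=n=3$, then $d=2$, $K=50$, and $\sigma=13/24$. Apply~\eqref{eqn:inv} to $\phi(e)=3^e+1-11\cdot27^{e-2}$, noting that $k_{0,1}=13/27$, $k_{0,2}=39/729$, and $k_{1,2}=4/27$. This gives
\[
Q+1-11S=\tfrac{147}{729}w_0+\tfrac{101}{27}w_1-w_2.
\]
By Lemma~\ref{lem:G}(i) we have $w_1\ge w_2/3$, so this is nonnegative. Hence $Q\ge119/24>63/13$, contrary to~\eqref{eqn:setup}.

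\subsection{The case $q=2$}

Now $t\ge2$ and $d\ge3$. The last inequality in~\eqref{eqn:setup} becomes
\begin{equation}\label{eqn:m}
(1-2^{-n})Q\le m,\qquad\text{where } m=2^{d-2}+1+2^{-t}(2^{d-1}-2).
\end{equation}
By~\eqref{eqn:AQ} and Lemma~\ref{lem:eps}, for all $\gamma>0$ and all $\beta$ we have
\begin{equation}\label{eqn:cert}
m+\beta-\gamma\sigma\ge\sum_jb_jW_j,\qquad\text{where } b_j=2^j-1+\beta-\gamma\varepsilon_j.
\end{equation}
Since $t\ge2$, we have $-\varepsilon_{d-1}\ge3\cdot2^{-d-1}$. If $d\ge4$, $\beta=3/8$, and $\gamma\le3\cdot2^{d-1}+1$, then Lemma~\ref{lem:eps} gives $\gamma\varepsilon_0<3/8$ and $\gamma\varepsilon_j<1$ for $1\le j\le d-2$. Thus $b_j\ge0$ for all $j\le d-2$. We distinguish five cases.

\smallskip
\emph{Case 1: $t<d$ and $d\ge4$.} Take $\beta=3/8$ and $\gamma=3\cdot2^{d-1}+1$. Then
\[
b_{d-1}\ge2^{d-1}+\tfrac{13}8=-b_d,\qquad b_{d+1}=2^{d-1}-\tfrac{13}8\ge-\tfrac13b_d,
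\]
and all other $b_j$ are nonnegative. By Lemma~\ref{lem:G}(ii) and~\eqref{eqn:cert},
\[
\gamma\sigma-\tfrac38\le m\le\tfrac38\,2^d+\tfrac12.
\]
For $d=4$,~\eqref{eqn:sigma} gives $\sigma>0.2753$, so the left hand side exceeds $6.507$, whereas the right hand side is $6.5$. For $d\ge5$, it gives $\sigma>0.273-2^{-d-2}$, so the left hand side exceeds $0.4095\cdot2^d-0.485$. This is again too large.

\smallskip
\emph{Case 2: $(t,d)=(2,3)$.} Take $\beta=1/8$ and $\gamma=13$. Then $b_2>5.97$, $b_3=-5.875$, $b_4=2.125$, and all other $b_j$ are nonnegative. Lemma~\ref{lem:G}(ii) gives $13\sigma-\frac18\le m=3.5$. This is false, since $\sigma=\frac{21}{64}-\frac1{60}-\frac1{32}>0.28$.

\smallskip
\emph{Case 3: $d=4$ and $t\in\{4,5\}$.} Take $\beta=3/8$ and $\gamma=19$. Then $b_3>9.15$, $b_4=-3.625$, and all other $b_j$ are nonnegative. Lemma~\ref{lem:G}(iii) gives $19\sigma-\frac38\le m\le5.375$. But $\zeta\le1/384$ and $\pi>0.938$, so $\sigma>0.3028$ and $19\sigma-\frac38>5.378$.

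\smallskip
\emph{Case 4: $t\ge d\ge5$.} Here $\zeta/\pi<0.0007$, and we compare Lemma~\ref{lem:LP} with~\eqref{eqn:m}. For $d=5$ we have $\sigma>0.2968$ and obtain $9.49<Q<9.45$. For $d\ge6$ we have $\sigma>0.288$ and obtain
\[
0.288\cdot2^d-0.2<Q<0.258\cdot2^d+1.001.
\]
Both conclusions are absurd.

\smallskip
\emph{Case 5: $d=3$ and $t\ge3$, or $d=4$ and $t\ge6$.} These parameters are excluded by Propositions~\ref{pro:d3} and~\ref{pro:d4} in Section~\ref{sec:small}. This completes the proof.\qed

\section{Proof of Theorem~\ref{thm:ball}}\label{sec:ball}

Here $q=d=2$. Put $k=2^{n-1}-1\ge7$, so that $L=k$ and $K=2k+3$. Note that $k$ is also the number of $2$-spaces through a given nonzero vector. The sets in the statement are anticodes of size $1+(2k+1)k>h$.

Let $Y\subseteq G_n$ be an anticode of at least this size. By Proposition~\ref{pro:sparse} and~\eqref{eqn:sigma}, some element of $Y$ has degree at most $K$. After multiplying by its inverse, we may assume that it is the identity. Then $Z=\{y-1:y\in Y,\ \rk(y-1)=2\}$ satisfies
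\begin{equation}\label{eqn:Z}
\abs Z\ge2k^2-k-3.
\end{equation}
The right hand side equals $88$ for $n=4$.

Let $\Gamma$ be the bipartite graph whose edges are the pairs $(I,R)$ formed by the column and row spaces of elements of $Z$. We say that an edge, and each of its ends, \emph{carries} the corresponding elements. An edge carries at most $6$ elements. Since $1+z$ is invertible for $z\in Z$, it carries at most $2$ unless $R$ annihilates $I$. For $n=4$, at most one edge at each vertex has this property.

Let $z$ and $z'$ be carried by $(I,R)$ and $(I',R')$. Since $\rk(z-z')\le2$, we have
\begin{equation}\label{eqn:meet}
R\ne R'\ \Rightarrow\ I\cap I'\ne0,\qquad I\ne I'\ \Rightarrow\ R\cap R'\ne0.
\end{equation}
Given nonzero $u\in I$ and $v\in R$, two of the six matrices with these column and row spaces have the form $uv'+u'v$. The other four have the form $uv+u'v'$. We call these \emph{type $0$} and \emph{type $1$}. Suppose that the two edges are disjoint, with $I\cap I'=\ang u$ and $R\cap R'=\ang v$. Viewed as a $3\times3$ matrix, $z-z'$ has determinant equal to the sum of the types of $z$ and $z'$. So the types agree. In particular, an edge that is disjoint from another edge carries at most $4$ elements.

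Let $\tau$ be the smallest size of a vertex cover of $\Gamma$. By K\H{o}nig's theorem there is a matching of size $\tau$. Each vertex of a smallest cover lies on exactly one of its edges.

If $\tau=1$, then $1+Z$ lies in a flat through $1$. This flat contains $3k\ge K$ invertible neighbours of $1$, so $\abs Y\le h$, a contradiction.

If $\tau=2$, then by~\eqref{eqn:meet} each cover vertex lies on at most $3k-2$ edges, all but one of which carry at most $4$ elements. So $\abs Z\le24k-12$. For $n=4$ we even have $\abs Z\le2(2\cdot19+4)=84$. This contradicts~\eqref{eqn:Z}.

If $\tau\in\{3,4\}$, then the spaces adjacent to a cover vertex meet $\tau-1$ distinct $2$-spaces, which meet pairwise. So the vertex lies on at most $k+4$ edges, each carrying at most $4$ elements. Hence $\abs Z\le16(k+4)$, which contradicts~\eqref{eqn:Z} for $n\ge5$. For $n=4$, a cover vertex carries at most $2\cdot11+2=24$ elements, which forces $\tau=4$. A \emph{pencil} consists of the three $2$-spaces between a $1$-space and a $3$-space. If the three spaces above do not form a pencil, then the vertex lies on at most $7$ edges and carries at most $16$ elements. Four distinct $2$-spaces include at most one pencil, so this applies to at least two cover vertices. Thus $\abs Z\le80$, a contradiction.

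Therefore $\tau\ge5$. Suppose that two of the column spaces, $I_1$ and $I_2$, intersect trivially. By~\eqref{eqn:meet} they are adjacent to the same $R$, and every edge avoiding $R$ has as its column space one of the nine $2$-spaces meeting both $I_1$ and $I_2$. These nine spaces split into three triples whose members pairwise intersect trivially. By~\eqref{eqn:meet}, one vertex covers all edges at such a triple. This gives $\tau\le4$. So the column spaces meet pairwise, and hence they share a nonzero vector or lie in a common $3$-space. The same holds for the row spaces.

If both families lie in $3$-spaces, then $Z$ is a set of $3\times3$ matrices meeting each additive coset of a copy of $\FF_8$ at most once. So $\abs Z\le64$, contrary to~\eqref{eqn:Z}.

Suppose next that the column spaces lie in a $3$-space $P$ and the row spaces share a vector $v$. Write $z=wv+uv'$, where $v'$ is one of the $k$ nonzero vectors in a fixed complement of $\ang v$. Attach to $z$ the pair $\{w,w+u\}\subseteq P\setminus\{0\}$, the \emph{direction} $u$, and the \emph{colour} $v'$. Each coloured pair comes from two matrices. Pairs that differ in both direction and colour must intersect, since $\rk(z-z')\le2$. Assign distinct colours to the seven directions at random, and keep the pairs that have the colour assigned to their direction. If the kept pairs intersect pairwise, there are at most $6$ of them. If two of them are disjoint, then either all have the same direction or all others join these two, and again there are at most $6$. Averaging gives $\abs Z\le12k$, contrary to~\eqref{eqn:Z}. The transposed case is the same.

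So the column spaces share a vector $u$ and the row spaces share a vector $v$. If elements of both types occurred, then the ends of their two edges would cover $\Gamma$. If all elements have type $0$, then $1+Z\subseteq1+uV^*+Vv$. This is a union of disjoint lines and has size $2^{2n-1}$, so $\abs Z\le(k+1)^2$, contrary to~\eqref{eqn:Z}. Hence all elements have type $1$, and $1+Z$ consists of neighbours of $x=1+uv$.

If some $y\in Y$ were at distance $2$ or $3$ from $x$, then Lemma~\ref{lem:rank}(i) would give $\abs Z\le12k-3$ or $\abs Z\le49$, respectively. If $x$ were singular, it would have only $(k+1)^2$ invertible neighbours. All of this is excluded by~\eqref{eqn:Z}. Hence $x\in G_n$ and $\rk(y-x)\le1$ for all $y\in Y$.\qed

\section{Binary anticodes of diameters three and four}\label{sec:small}

Throughout this section $q=2$. For $d=3$ we solve the linear program on the group $G_n$ exactly. This is the strategy of~\cite{EFP,ES}, except that we select a few characters rather than a few conjugacy classes.

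\begin{proposition}\label{pro:d3}
There is no counterexample with $d=3$ and $n\ge6$.
\end{proposition}
\begin{proof}
Let $\delta$ be the characteristic function of the identity, and put $F=\delta-1/h$. We shall find a set $\Omega\subseteq\Lambda_n$, whose members satisfy $\ul(X-1)_1\le2$, and positive masses $p_{\ul}$ such that
\begin{equation}\label{eqn:system}
\sum_{\ul\in\Omega}p_{\ul}\,r_{\um}(\ul)=T_{\um}(F)\qquad\text{for all }\um\in\Lambda_0\cup\dots\cup\Lambda_3.
\end{equation}
Write $\alpha f^k$ for the map $X-1\mapsto\alpha$, $f\mapsto(k)$. Let $f_2$ be the irreducible quadratic, and let $f_3$ and $\tilde f_3$ be the irreducible cubics. Put $z=2^{-n}\le1/64$ and $u_m=\prod_{i<m}2(1-2^iz)$. For $\um\in\Lambda_m$ we have $T_{\um}(\delta)=u_m\rho(\um)$. Also $T_{\um}(1)$ equals $\psi_n/\psi_{n-m}$ if $\um=(m)$ and is zero otherwise. So both sides of~\eqref{eqn:system} vanish for $\um=(3)$, and ten equations remain.

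Six of them have $\um$ supported on $X-1$. These involve only the total mass $p(\alpha)$ of those $\ul$ with $\ul(X-1)=\alpha$. The equation for $\um=\varnothing$ is $\sum_\alpha p(\alpha)=1-64z^3/21$. The following table gives $r_{\um}(\alpha)$ and $T_{\um}(F)$ for the other five, where $\eta=(1-z)(1-4z)$.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|ccccc}
\alpha\ \backslash\ \um&(1)&(2)&(1^2)&(2,1)&(1^3)\\\hline
(1)&1&0&0&0&0\\
(2)&3&3&0&0&0\\
(1^2)&3/2&0&3/2&0&0\\
(2,1)&7/2&7/2&7/2&7/2&0\\
(2,2)&9/2&21/4&21/2&63/4&0\\
(2,1^{n-2})&4(1-z)&4(1-z)&8\eta&8\eta&16\eta(1-8z)\\\hline
T_{\um}(F)&u_1(1-\frac{32}{21}z^2)&u_2(\frac13-\frac8{21}z)&\frac23u_2&\frac27u_3&\frac8{21}u_3
\end{array}
\]
We use these six partitions and $\varnothing$, and treat $b=p(2,1)$ as a parameter. Put $s=(1-z)(1-2z)/(1-8z)$. Back substitution gives
\begin{align*}
p(2,1^{n-2})&=\frac{4(1-2z)}{21(1-8z)},\\
p(2,2)&=\tfrac{64}{1323}\,s(1-4z)(1-24z)-\tfrac29b,\\
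p(2)&=\tfrac1{189}\,s(20-320z-768z^2)-\tfrac79b,\\
p(1^2)&=\tfrac2{189}\,s(40-64z-3072z^2)-\tfrac79b,\\
p(1)&=(1-z)\Big(\frac{10}{147}+\frac{264z+6912z^2-35328z^3}{441(1-8z)}-\frac{64z^2}{21}\Big)+b.
\end{align*}
We have $1\le s\le1.09$ and $s(1-16z)\le1$. So for $b=0$ these five numbers lie in
\[
[0.19,0.211],\quad[0.028,0.049],\quad[0.078,0.106],\quad[0.404,0.462],\quad[0.066,0.084],
\]
respectively. Hence $p(\varnothing)\ge0.087-\frac29b$. For $0\le b\le0.036$ we obtain
\begin{equation}\label{eqn:budget}
p(2,2)\ge0.02,\quad p(2)\ge0.05,\quad p(1^2)\ge0.37,\quad p(1)\ge0.066,\quad p(\varnothing)\ge0.07.
\end{equation}

We now distribute these masses so as to satisfy the other four equations. For $\um=f_2$ and $\um=(1)f_2$, the right hand sides are $u_2/3\le4/3$ and $(2-8z)u_2/3$. A unit mass on $\alpha f_2^k$ contributes $4^k-1$ and $r_{(1)}(\alpha)(4^k-1)$ to the left hand sides.
\begin{itemize}
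\item If $n$ is odd, use $(2,1)f_2^{(n-3)/2}$ and $(1)f_2^{(n-1)/2}$. Both masses are positive because $1<2-8z<7/2$. The first is $b\le\frac25\cdot\frac43\cdot\frac1{15}<0.036$. The second is at most $\frac43\cdot\frac1{63}<0.022$.
\item If $n\ge8$ is even, take $b=0$ and use $(2)f_2^{(n-2)/2}$ and $(1^2)f_2^{(n-2)/2}$. Both masses are positive because $3/2<2-8z<3$, and their sum is less than $0.022$.
\item If $n=6$, take $b=0$ and put the whole of $p(2,2)=0.0308\ldots$ on $(2,2)f_2$. The remaining right hand sides are $1.178\ldots$ and $1.967\ldots$. They are met by masses $0.008\ldots$ on $(2)f_2^2$ and $0.069\ldots$ on $(1^2)f_2^2$.
\end{itemize}
For $\um=f_3$ and $\um=\tilde f_3$, the right hand side is $u_3/7$, which lies in $[1,8/7]$. If $n=7$, first split $p(2,2)$ equally between $(2,2)f_3$ and $(2,2)\tilde f_3$. This contributes less than $0.18$ to each equation. For every $n$, supply what is missing by masses on $\alpha f_3^k$ and $\alpha\tilde f_3^k$, where $k=\lfloor n/3\rfloor$ and $\alpha=(1^{n-3k})$. A unit mass contributes $8^k-1\ge63$, so the total mass needed is less than $0.037$.

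By~\eqref{eqn:budget}, positive mass is left over for each $\alpha$ with $\abs\alpha\le2$, and for $\alpha=(2,2)$ if $n\ge8$. Put it on $\alpha f$ for an irreducible $f$ of degree $n-\abs\alpha\ge4$. This does not affect the last four equations, so~\eqref{eqn:system} is solved.

Let $Y$ be a counterexample. By~\eqref{eqn:moment} and Lemma~\ref{lem:moments},
\[
0\ge\abs Y-\frac{\abs Y^2}h=\sum_{x,y\in Y}F(x^{-1}y)=\sum_{\ul\in\Omega}\frac{p_{\ul}}{\chi^{\ul}(1)}\sum_{x,y\in Y}\chi^{\ul}(x^{-1}y).
\]
The last inner sum is the squared norm of the image of $\sum_{y\in Y}y$ in a unitary representation with character $\chi^{\ul}$. So these images vanish, and
\begin{equation}\label{eqn:design}
\sum_{y\in Y}\chi^{\ul}(x^{-1}y)=0\qquad\text{for all $x\in Y$ and $\ul\in\Omega$}.
\end{equation}
If signs are ignored, the procedure above solves the ten equations for arbitrary right hand sides, using the same set $\Omega$. Let $F'$ be the characteristic function of the transvections minus $7L\delta$. Since $H_3$ contains exactly $7L$ transvections, we have $T_{(3)}(F')=0$. By Lemma~\ref{lem:moments}, $F'$ agrees on $\{x:\rk(x-1)\le3\}$ with a combination of the characters indexed by $\Omega$. Now~\eqref{eqn:design} shows that every element of $Y$ has degree $7L$. Since $7L>2^{n+1}+17=K$, this contradicts Proposition~\ref{pro:sparse} and~\eqref{eqn:sigma}.
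\end{proof}

For $d=4$ we strengthen the argument of Section~\ref{sec:main} by adding singular matrices to $Y$.

\begin{proposition}\label{pro:d4}
There is no counterexample with $d=4$ and $n\ge10$.
\end{proposition}
\begin{proof}
Extend a counterexample $Y$ to a maximal anticode $\bar Y$ in $M_n$. Call a line \emph{full} if it lies in $\bar Y$. By maximality and Lemma~\ref{lem:rank}(i), the line $x+uV^*$ through $x\in\bar Y$ is full if and only if $u$ lies in the column space of $y-x$ for every $y\in\bar Y$ opposite to $x$. These vectors $u$ form a subspace, of dimension $a(x)$ say. Define $b(x)$ in the same way for the lines $x+Vv$. Then $x$ lies on $\ell(x)=2^{a(x)}+2^{b(x)}-2$ full lines.

Call $x\in\bar Y$ \emph{central} if no element of $\bar Y$ is opposite to it. If $x$ is not central, then Lemma~\ref{lem:rank}(i) has three consequences. The neighbours of $x$ in $\bar Y$ lie on $30$ lines through $x$, which include all full ones. A line through $x$ that is not full contains at most $15$ of these neighbours. A full line through $x$ contains at most $8$ central elements.

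Let $B=\{x\in\bar Y:\ell(x)>8\}$. This set contains all central elements. For $x\in B$, either $a(x)+b(x)\ge5$ or $\{a(x),b(x)\}=\{0,4\}$. If $x,y\in B$ are opposite, then Lemma~\ref{lem:rank}(ii) gives $a(x)+b(y)\le4$ and $a(y)+b(x)\le4$. So, up to transposition, $a(x)=a(y)=4$ and $b(x)=b(y)=0$. The full lines through $x$ then span a flat $C$, which contains $y$ and all elements of $\bar Y$ opposite to $y$. Applying Lemma~\ref{lem:near} to some $w\in\bar Y\setminus C$, we see that $x$ is opposite to at most $140\cdot2^{2n}$ elements of $B$. Since $\pi>0.98$, Lemma~\ref{lem:few} gives
\[
\abs B\le1.15\cdot2^{3n}<0.00113\cdot2^{4n}.
\]

As in the Caro--Wei bound, we use weights that are essentially reciprocal degrees. Put $g(x)=1/(\ell(x)+1.64)$ for $x\in\bar Y\setminus B$ and $g(x)=0$ otherwise. Since $2g(x)g(y)\le g(x)^2+g(y)^2$, we have
\[
Q+\tfrac15A_0\le\sum_{x\in\bar Y\setminus B}\Big(\frac65+\ell(x)+\frac{450}{2^n-1}\Big)g(x)^2\le\sum_xg(x).
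\]
Lemma~\ref{lem:LP} therefore implies that
\begin{equation}\label{eqn:upper}
\sum_xg(x)\le\frac{2^{4n}}{16.2}<0.0618\cdot2^{4n}.
\end{equation}

Let $E$ be the set of singular elements of $\bar Y\setminus B$. A full line meeting $Y\setminus B$ contains $2^{n-1}$ invertible elements. It also contains at least $2^{n-1}-8\ge\frac{63}{64}\,2^{n-1}$ singular elements that are not central. Counting incidences with these lines gives
\[
\sum_{x\in E}\ell(x)\ge\frac{63}{64}\sum_{x\in Y\setminus B}\ell(x)-30\abs B.
\]
For $x\in E$ we have $g(x)\ge\ell(x)/77.12$, because $\ell(x)\le8$. Hence
\[
\sum_xg(x)\ge\sum_{x\in Y\setminus B}\Big(\frac1{\ell(x)+1.64}+\frac{63\,\ell(x)}{64\cdot77.12}\Big)-\frac{30\abs B}{77.12}.
\]
Each summand exceeds $0.205$, the minimum being attained at $\ell(x)=7$. Since $\abs Y>0.3076\cdot2^{4n}$, the right hand side exceeds $0.0623\cdot2^{4n}$. This contradicts~\eqref{eqn:upper}.
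\end{proof}

\begin{thebibliography}{99}

\bibitem{Aha} M.~Ahanjideh, \emph{On the largest intersecting set in $\mathrm{GL}_2(q)$ and some of its subgroups}, C. R. Math. Acad. Sci. Paris \textbf{360} (2022), 497--502.

\bibitem{AK} R.~Ahlswede and L.~H. Khachatrian, \emph{The complete intersection theorem for systems of finite sets}, European J. Combin. \textbf{18} (1997), 125--136.

\bibitem{Del} Ph.~Delsarte, \emph{Bilinear forms over a finite field, with applications to coding theory}, J. Combin. Theory Ser. A \textbf{25} (1978), 226--241.

\bibitem{EFP} D.~Ellis, E.~Friedgut, and H.~Pilpel, \emph{Intersecting families of permutations}, J. Amer. Math. Soc. \textbf{24} (2011), 649--682.

\bibitem{EKL} D.~Ellis, G.~Kindler, and N.~Lifshitz, \emph{Forbidden intersection problems for families of linear maps}, arXiv:2208.04674.

\bibitem{EKR} P.~Erd\H{o}s, C.~Ko, and R.~Rado, \emph{Intersection theorems for systems of finite sets}, Quart. J. Math. Oxford Ser. (2) \textbf{12} (1961), 313--320.

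\bibitem{ES} A.~Ernst and K.-U. Schmidt, \emph{Intersection theorems for finite general linear groups}, arXiv:2205.08456.

\bibitem{Fla} H.~Flanders, \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. \textbf{37} (1962), 10--16.

\bibitem{Gre} J.~A. Green, \emph{The characters of the finite general linear groups}, Trans. Amer. Math. Soc. \textbf{80} (1955), 402--447.

\bibitem{GW} J.~Guo and K.~Wang, \emph{An Erd\H{o}s-Ko-Rado theorem in general linear groups}, arXiv:1107.3178.

\bibitem{Hua} T.~Huang, \emph{An analogue of the Erd\H{o}s-Ko-Rado theorem for the distance-regular graphs of bilinear forms}, Discrete Math. \textbf{64} (1987), 191--198.

\bibitem{KKLS} N.~Keller, A.~Kupavskii, N.~Lifshitz, and O.~Sheinfeld, \emph{A complete intersection theorem for large permutation groups}, arXiv:2607.00318.

\bibitem{KLS} E.~Kelman, N.~Lindzey, and O.~Sheinfeld, \emph{Forbidden intersection theorems for matrix spaces}, arXiv:2606.12380.

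\bibitem{Mac} I.~G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem{MS1} K.~Meagher and P.~Spiga, \emph{An Erd\H{o}s-Ko-Rado theorem for the derangement graph of $\mathrm{PGL}(2,q)$ acting on the projective line}, J. Combin. Theory Ser. A \textbf{118} (2011), 532--544.

\bibitem{MS2} K.~Meagher and P.~Spiga, \emph{An Erd\H{o}s-Ko-Rado theorem for the derangement graph of $\mathrm{PGL}_3(q)$ acting on the projective plane}, SIAM J. Discrete Math. \textbf{28} (2014), 918--941.

\bibitem{Spi} P.~Spiga, \emph{The Erd\H{o}s-Ko-Rado theorem for the derangement graph of the projective general linear group acting on the projective space}, J. Combin. Theory Ser. A \textbf{166} (2019), 59--90.

\bibitem{Tan} H.~Tanaka, \emph{Classification of subsets with minimal width and dual width in Grassmann, bilinear forms and dual polar graphs}, J. Combin. Theory Ser. A \textbf{113} (2006), 903--910.

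\end{thebibliography}

\end{document}
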